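\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\bb}{\mathsf b}
\newcommand{\tK}{\widetilde K}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks

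\begin{document}
\title{Dahlberg's Theorem for the fractional $p$-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study nonnegative solutions $u$ to the fractional $p$-Laplace equation which vanish outside of a Lipschitz domain near a boundary point. We prove that $u/d^s$ has a positive and finite nontangential limit almost everywhere, and that this limit satisfies a reverse H\"older inequality with an exponent larger than $p$. All $1<p<\infty$, all $0<s<1$ and all Lipschitz constants are allowed, and the estimates are robust as $s\to1-$. As applications we obtain the nonlinear Dahlberg theorem for the $(s,p)$-harmonic measure, two-sided estimates in chord-arc domains, and an almost everywhere Hopf lemma in arbitrary open sets.
\end{abstract}
\maketitle

\section{Introduction}

In 1977 Dahlberg \cite{Dah77} showed that the harmonic measure and the surface measure of a Lipschitz domain $\Omega\subset\R^d$ are mutually absolutely continuous, and that the density satisfies a reverse H\"older inequality with exponent $2$. This is the reason why the Dirichlet problem can be solved for data in $L^2(\partial\Omega)$. The theorem has a formulation which does not refer to linearity. Let $d_x:=\dist(x,\partial\Omega)$. If a positive harmonic function $u$ vanishes on a portion of the boundary, then $u(x)/d_x$ has a positive nontangential limit almost everywhere on this portion, and the limit satisfies a reverse H\"older inequality. In this form the theorem was extended to the $p$-Laplacian by Lewis and Nystr\"om \cite{LN07,LN08}.

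For nonlocal operators the role of $d_x$ is played by $d_x^s$. Grube, Hensiek and Schefer \cite{GHS24} solved the Dirichlet problem for $2s$-stable operators in $C^{1,\alpha}$-domains for exterior data in $L^2(\Omega^c;\tau_s)$, where $\tau_s\approx(1-s)d_x^{-s}$ near $\partial\Omega$, with estimates that are robust as $s\to1-$. Their proof rests on the comparability of the expected exit time with $d_x^s$, which fails at corners. Lipschitz domains were reached recently by Colombo, Fern\'andez-Real and Ros-Oton \cite{CFR26}, by means of Green functions, Poisson kernels and the boundary Harnack principle. Both works treat linear equations.

In this work we consider, for $d\ge2$, $1<p<\infty$ and $0<s<1$, the nonlinear operators
\begin{equation}\label{eq:L}
Lu(x):=\text{p.v.}\int_{\R^d}J\big(u(x)-u(y)\big)K(x-y)\dd y,\qquad J(\xi):=|\xi|^{p-2}\xi,\qquad K(h):=(1-s)\frac{k(h/|h|)}{|h|^{d+sp}} .
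\end{equation}
We assume that $k$ is even, $k\ge\Lambda^{-1}$ and $\|k\|_{C^2(\mathbb S^{d-1})}\le\Lambda$. The choice $k=1$ gives the fractional $p$-Laplacian. Our aim is to prove Dahlberg's theorem for $L$ without any smallness of the Lipschitz constant, without restrictions on $s$ and $p$, and with constants that stay bounded as $s\to1-$.

We write $Du(x,y):=u(x)-u(y)$ and $\cE(u,\psi):=\iint J(Du)\,D\psi\,K(x-y)\dd x\dd y$. Given a ball $B$, we call $u$ a solution to
\begin{equation}\label{eq:main}
\begin{split}
Lu&=0\quad\text{in }\Omega\cap B,\\
u&=0\quad\text{on }B\setminus\Omega,
\end{split}
\end{equation}
if $\int_B\int_{\R^d}|Du|^pK<\infty$, $u=0$ a.e.\ on $B\setminus\Omega$, and $\cE(u,\psi)=0$ for all $\psi\in W^{s,p}(\R^d)$ which have compact support in $B$ and vanish a.e.\ outside of $\Omega$. In a Lipschitz domain it is equivalent to test with $C_c^\infty(\Omega\cap B)$.

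\subsection{The main result}
For $z\in\partial\Omega$ we set
\[
\Gamma(z):=\{x\in\Omega\mid |x-z|<A\,d_x\},\qquad \cN_r(g)(z):=\sup_{\Gamma(z)\cap B_r(z)}|g| .
\]
The aperture $A$ is fixed so large that $z\in\overline{\Gamma(z)}$ for all $z$. If $\Omega$ has Lipschitz constant $M$, we take $A=2+2M$.

\begin{theorem}\label{th:main}
Let $\Omega\subset\R^d$ be a bounded Lipschitz domain with Lipschitz constant $M$, $1<p<\infty$ and $s_\star\in(0,1)$. There exist $\eps>0$ and $C,N\ge1$, depending only on $d,p,s_\star,\Lambda,M$, and $r_0=r_0(\Omega)>0$ such that the following holds. Let $s\in[s_\star,1)$, $z_0\in\partial\Omega$, $0<Nr\le r_0$, and let $u\ge0$, $u\not\equiv0$, be a solution to \eqref{eq:main} with $B=B_{Nr}(z_0)$. Set $\Sigma:=\partial\Omega\cap B_r(z_0)$. Then the nontangential limit
\begin{equation}\label{eq:limit}
\partial^su(z):=\lim_{x\to z}\frac{u(x)}{d_x^s}
\end{equation}
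exists and belongs to $(0,\infty)$ for $\cH^{d-1}$-a.e.\ $z\in\Sigma$. Furthermore,
\begin{equation}\label{eq:estimate}
C^{-1}\Big(\fint_\Sigma\cN_r\Big(\frac u{d^s}\Big)^{p+\eps}\dd\cH^{d-1}\Big)^{\frac1{p+\eps}}
\le r^{-s}\sup_{B_r(z_0)}u\le
C\Big(\fint_\Sigma\cN_r\Big(\frac{d^s}u\Big)^{\eps}\dd\cH^{d-1}\Big)^{-\frac1\eps}.
\end{equation}
\end{theorem}

Since \eqref{eq:estimate} applies to all smaller balls, $(\partial^su)^p$ is locally an $A_\infty$-weight and $\log\partial^su$ has bounded mean oscillation. For $p\ne2$, the previous results on the exact rate $d_x^s$ that we know of require a smooth boundary, see Section~\ref{sec:literature}.

Our first application concerns the nonlinear analogue of harmonic measure. Let $B$ be a ball with $4B\subset\Omega$. The capacitary potential $u_B$ is the minimizer of $\iint|Du|^pK$ subject to $u=1$ on $B$ and $u=0$ on $\Omega^c$. For $y\in\overline\Omega^c$ let
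\[
\omega(y):=-Lu_B(y)=\int_\Omega u_B(x)^{p-1}K(x-y)\dd x,\qquad
\tau_s(y):=\frac{1-s}{d_y^s(1+d_y)^{d+s(p-1)}} .
\]
We call $\omega(y)\dd y$ the $(s,p)$-harmonic measure. The weight $\tau_s$ is that of the trace theory in \cite{GK25}. For $p=2$ it is comparable to the weight in \cite{GHS24}.

\begin{corollary}\label{cor:measure}
Let $\Omega$ be a bounded Lipschitz domain. There exist $\eps,C>0$, depending only on $d,p,s_\star,\Lambda,\Omega,B$, such that for all $s\in[s_\star,1)$
\[
\int_{\Omega^c}\Big(\frac\omega{\tau_s}\Big)^{\frac p{p-1}+\eps}\tau_s\dd y+\int_{\Omega^c}\Big(\frac\omega{\tau_s}\Big)^{-\eps}\tau_s\dd y\le C .
\]
\end{corollary}

Thus $\omega$ and $\tau_s$ are quantitatively absolutely continuous with respect to each other, uniformly in $s$. For $p=2$ the first bound is the dual form of $L^2(\Omega^c;\tau_s)$-solvability and is due to \cite{CFR26}.

The next two results go beyond Lipschitz domains. A chord-arc domain is an NTA domain with Ahlfors regular boundary.

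\begin{corollary}\label{cor:cad}
In a bounded chord-arc domain, \eqref{eq:estimate} holds with $p+\eps$ replaced by $\eps$. The constants depend on the chord-arc character and on $A$ in place of $M$.
\end{corollary}

\begin{corollary}\label{cor:hopf}
Let $O\subset\R^d$ be any open set. Let $u\ge0$ be a weak supersolution on compact subsets of $O$ which is positive and lower semicontinuous in $O$. Then $\cH^{d-1}$-a.e.\ $z\in\partial O$ has the following property. If $O$ contains a truncated open cone with vertex $z$ and axis $\theta$, then $\liminf_{t\to0+}t^{-s}u(z+t\theta)>0$.
\end{corollary}

\begin{remark}[Nonlocal to local]
Let $s_i\to1-$ and let corresponding solutions $u_i$ converge locally uniformly in $\Omega\cap B$ to a positive function $u$. By Fatou's lemma and Lemma~\ref{lem:carleson}, $u$ satisfies \eqref{eq:estimate} with $s=1$. This is the estimate known for $p$-harmonic functions from \cite{LN07,LN08}.
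\end{remark}

\begin{remark}
We use the smoothness and the positivity of $k$. Hence the measurable kernels of \cite{CFR26} and the singular ones of \cite{GHS24} are not covered. For $p\neq2$ there is no duality, and we make no claim about solvability for exterior data in Lebesgue spaces.
\end{remark}

\subsection{Strategy of the Proof}
In the local theory two measures live on $\partial\Omega$, with densities $|\nabla u|^{p-1}$ and $|\nabla u|^p$. The first comes from the equation and the second from the Rellich identity. Comparing them gives the reverse H\"older inequality, see \cite{JK80,LN07}. In the nonlocal case the first measure is spread over $\Omega^c$, and this comparison is lost. Vertical domain variations still produce a measure $\mu$ on $\partial\Omega$, formally with a density comparable to $(\partial^su)^p$. The problem is to show that $\mu$ and $\cH^{d-1}$ are mutually absolutely continuous.

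We flatten the boundary, denote the height by $t$, and study $f:=\log(u/t^s)$. The main step, Proposition~\ref{prop:square}, is a Carleson measure estimate for the squared oscillation of $f$. For $p=2$ and $s=1$ in a half-space, the linearized equation for $f$ is $\dv(t^2\nabla f)=0$, and testing it with $ft^{\sigma-1}$ controls
\[
\int t^{1+\sigma}|\nabla f|^2+\frac{\sigma(1-\sigma)}2\int t^{\sigma-1}f^2
\]
uniformly as $\sigma\to0+$. In the nonlinear case $f$ is not small and the linearization may degenerate. We test with $\sinh(\nu f)\,u^{1-p}t^{sp-1+\sigma}$ instead. For large $\nu$ the convexity of $\cosh(\nu\,\cdot)$ dominates all nonlinear errors, see Lemma~\ref{lem:pointwise}, and the remaining term has a sign by the identity \eqref{eq:drift}. So the oscillation of $f$ on $1/\sigma$ scales together is bounded by its oscillation on one scale and by the deviation of $\partial\Omega$ from a plane. Summing over all scales and choosing $\sigma$ small closes the estimate.

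Next we show that the averages of $\mu$ agree with those for a half-space solution, up to an error which is \emph{linear} in the oscillation of $f$. Then the Carleson estimate implies that $\mu$ is an $A_\infty$-weight. We use neither gradient estimates for $u$ nor a boundary Harnack principle in $\Omega$.

\subsection{Related literature}\label{sec:literature}
Interior H\"older and Harnack estimates for \eqref{eq:L} were proved in \cite{DKP14,DKP16}. We use the robust versions from \cite{CKW23}. In $C^{1,1}$-domains, the bound $|u|\le Cd^s$ is due to \cite{IMS16}, and the H\"older continuity of $u/d^s$ to \cite{IMS20,IM24}. A Pohozaev identity in $C^2$-domains is proved in \cite{Ort26} for $s>1/2-1/p$. In sufficiently flat Reifenberg domains, integrability estimates for $u/d^s$ were obtained in \cite{BKS25} and boundary Harnack inequalities in \cite{Nys26}. These domains include Lipschitz domains with a small constant. For general Lipschitz domains, \cite{BLN24} contains Besov regularity estimates. In the linear case, \cite{CFR26} proves two-sided $L^2$-estimates on parallel surfaces for the quotient of the Green function and $d^s$. The local counterpart of Corollary~\ref{cor:cad} is in \cite{LN12}.

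Several of our ideas have precedents. Carleson estimates for the distance of a Green function from affine functions, and for the logarithm of its quotient with a distance function, appear in \cite{DLM22,FLM22}. The passage from such estimates to $A_\infty$ goes back to \cite{FKP91}, see also \cite{BTZ21}. The flattening is that of Dahlberg, Kenig and Stein \cite{Dah86}. The measure $\mu$ is a weak form of the boundary term in the fractional Pohozaev identity \cite{RS14,DFW24}. The functions $V_b$ below are the shifted $N$-functions of \cite{DE08}.

\subsection{Outline}
Section~\ref{sec:prelim} contains the notation and pointwise bounds. In Section~\ref{sec:ineq} we prove the square function estimate. Theorem~\ref{th:main} is proved in Section~\ref{sec:proof} and the corollaries in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

The symbols $\lesssim$, $\approx$ and the constants $c,C$ depend only on $d,p,s_\star,\Lambda,M$. Further dependence is shown by a subscript. We set $n:=d-1$, write $x=(x',t)$, and denote the last coordinate of $x$ also by $t_x$. Let $\HH:=\{t>0\}$, let $\Delta_r(z)$ be a ball in $\R^n$, $Q_r(z):=\Delta_r(z)\times(-r,r)$ and $Q_r^+(z):=Q_r(z)\cap\HH$. The center is omitted if $z=0$. In double integrals we write $g_x=g(x)$ and $h=x-y$, and we omit $\mathrm dx\,\mathrm dy$.

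For $u\ge0$ let $\Tail(u;R)^{p-1}:=(1-s)R^{sp}\int_{B_R^c}u^{p-1}|y|^{-d-sp}\dd y$. By \cite[Theorem 1.1, Lemma 5.1, Corollary 3.3, Theorem 4.1]{CKW23} we have, for all $\theta\in(0,1]$ and some $\theta_0\approx1$,
\begin{align}
\sup_{B_R}u+\Tail(u;R)&\lesssim\inf_{B_R}u&&\text{if $Lu=0$ in $B_{2R}$},\label{eq:harnack}\\
\sup_{B_R}u&\le C_\theta\Big(\fint_{B_{2R}}u^\theta\Big)^{1/\theta}+C_\theta\Tail(u;R)&&\text{if $Lu\le0$ in $B_{2R}$},\label{eq:locbdd}\\
\Big(\fint_{B_{2R}}u^{\theta_0}\Big)^{1/\theta_0}&\lesssim\inf_{B_R}u&&\text{if $Lu\ge0$ in $B_{2R}$}.\label{eq:weakharnack}
\end{align}
Solutions satisfy interior H\"older estimates in terms of the supremum and the tail \cite{DKP16}. We also use the comparison principle, which follows by testing with the positive part of a difference.

If $\ell$ is affine, then $L(\ell_+^s)=0$ in $\{\ell>0\}$, pointwise and weakly. In polar coordinates this reduces to the one-dimensional case, see \cite[Section 3]{IMS16}. We set
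\[
v(x):=t_+^s .
\]

\smallskip\noindent\textbf{Standing assumption.} Until the end of Section~\ref{sec:proof} we assume that $\Omega=\{t>\varphi(x')\}$, where $\varphi$ is $M$-Lipschitz and $\varphi(0)=0$, and that $u\ge0$, $u\not\equiv0$, solves \eqref{eq:main} in $B_N$. By \eqref{eq:harnack}, $u>0$ in $\Omega\cap B_N$. The equation is only used in boxes $Q_r(z)$ with $|z|,r\lesssim1$, and $N$ is taken sufficiently large for this.

Let $\vartheta\ge0$ be a smooth even function with integral one and support in $\Delta_{1/(2+4M)}$. We define
\[
\Psi(x):=\int_{\R^n}\varphi(x'-ty)\vartheta(y)\dd y,\qquad \Phi(x):=x+\Psi(x)e_d,\qquad U:=u\circ\Phi .
\]
Since $|\partial_t\Psi|\le1/2$, the maps $x+\theta\Psi(x)e_d$, $\theta\in[0,1]$, are uniformly bi-Lipschitz, and $\Phi(\HH)=\Omega$. The function $U$ solves the equation in $\HH$ with the kernel
\[
\tK(x,y):=K(\Phi_x-\Phi_y)(1+\partial_t\Psi(x))(1+\partial_t\Psi(y))\approx K(h),
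\]
and
\begin{equation}\label{eq:e}
|\tK-K|\lesssim eK,\qquad e(x,y):=|\nabla\Psi(x)|+|\nabla\Psi(y)|+\frac{|D\Psi|}{|h|}\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:carleson}
We have $U\approx U(z,r)$ on $\Delta_r(z)\times[r/2,2r]$, and
\[
\sup_{Q_r(z)}U^{p-1}+(1-s)r^{sp}\int_{\R^d}\frac{U(y)^{p-1}}{(r+|y-(z,0)|)^{d+sp}}\dd y\lesssim U(z,r)^{p-1}.
\]
Moreover, $Lu\le0$ in all of $B_N$.
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:harnack} along a Harnack chain. The bound on the integral is \eqref{eq:harnack} in a ball of radius $cr$ around $\Phi(z,r)$.

Let $0\le\psi\in C_c^\infty(B_N)$ and test the equation with $\psi_i:=\min\{\psi,iu\}$. Since $J(Du)D\psi_i\ge-|Du|^{p-1}|D\psi|$, Fatou's lemma gives $\cE(u,\psi\1_{\{u>0\}})\le0$. Also $J(Du)D(\psi\1_{\{u=0\}})\le0$ pointwise. Hence $Lu\le0$ in $B_N$. Iterating the first claim gives $U\le C(r/t)^CU(z,r)$ in $Q_{Cr}^+(z)$, so \eqref{eq:locbdd} with a small $\theta$ bounds the supremum.
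\end{proof}

\begin{lemma}\label{lem:flat}
There is a constant $R_1\ge10$ with the following property. If $U(0,1)\approx1$ and $|\varphi|\le\delta\le1/100$ on $\Delta_{2R_1}$, then
\[
(t-\delta)_+^s\lesssim u(x)\lesssim(t+\delta)_+^s\qquad\text{for }x\in Q_5 .
\]
\end{lemma}

\begin{proof}
\textit{Step 1:} We construct barriers. Let $0\le\eta\le1$ be smooth, with $\eta=0$ on $Q_5$ and $\eta=1$ off $Q_6$. For small $\tau>0$ set $\rho:=t\pm(\delta+\tau\eta)$ and $\zeta:=\rho_+^s$. Fix $x\in Q_8$ with $\rho(x)>0$, and let $\ell$ be the affine function tangent to $\rho$ at $x$. On $B_r(x)$ we have $|\rho-\ell|\le\varkappa_r:=C\tau\min\{r^2,r\}\le r$. The function $F(\xi):=J(\xi_+^s-\zeta_x)$ is nondecreasing and $|F(\xi)|\le|\xi-\rho_x|^{s(p-1)}$. Integrating first in the direction of $\nabla\ell$, we find
\[
\int_{B_r(x)}|F(\rho)-F(\ell)|\le\int_{B_r(x)}\big(F(\ell+\varkappa_r)-F(\ell-\varkappa_r)\big)\lesssim r^{d-1}\varkappa_r\,r^{s(p-1)} .
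\]
Since $L(\ell_+^s)(x)=0$, summation over dyadic $r$ gives
\[
|L\zeta(x)|\lesssim\tau(1-s)\sum_r\min\{r^{1-s},r^{-s}\}\lesssim\tau .
\]
Let $\psi_\pm:=\zeta\pm\frac12(1-\mathrm e^{-\zeta})$. Then $D\psi_\pm=(1\pm\frac12\mathrm e^{-\zeta_x})D\zeta\pm\xi$, where $\xi\ge0$ always and $\xi\approx|D\zeta|^2$ for $|h|\le1$. Hence
\[
\pm L\psi_\pm(x)\ge-C\tau+c\int_{|h|\le1}|D\zeta|^pK\dd y .
\]
The last integral is $\gtrsim1$, because $|D\zeta|\approx\rho_x^{s-1}|h|$ for $h$ in a cone around $e_d$ with $|h|\le c\rho_x$. We fix $\tau$ such that $\pm L\psi_\pm\ge c$ in $Q_8\cap\{\rho>0\}$. There $\psi_\pm$ is smooth with nonvanishing gradient. So the principal values converge locally uniformly \cite[Section 3]{KKL19}, and the inequalities hold weakly.

\textit{Step 2:} By Lemma~\ref{lem:carleson}, $\bar u:=u\1_{Q_9}$ is bounded by $C$ and satisfies $L\bar u\le C$ in $Q_8$. Outside of $Q_7\cap\{t>-\delta\}$ we have either $\bar u=0$ or $\psi_+\ge\tau^s$. The comparison principle gives $\bar u\le C\psi_+$.

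For large $R_1$ the function $\psi:=\psi_-\1_{Q_{R_1}}$ satisfies $L\psi\le-c+CR_1^{-s}\le0$ in $Q_7\cap\{\rho>0\}\subset\Omega$. Outside of this set, $\psi$ is nonzero only where $t>\delta+\tau$, and there $u\ge c$ by \eqref{eq:harnack}. Thus $u\ge c\psi$.
\end{proof}

\section{Functional inequalities}\label{sec:ineq}

\subsection{Inequalities for the nonlinearity}
Let $q:=\max\{p,2\}$ and
\[
j_b(\xi):=(|b|+|\xi|)^{p-2}|\xi|,\qquad V_b(\xi):=|\xi|\,j_b(\xi).
\]
Then $|J(b+\xi)-J(b)|\approx j_b(\xi)$. For $R\ge1$ the quotient $j_b(R\xi)/j_b(\xi)$ lies between $R^{\min\{1,p-1\}}$ and $R^{q-1}$. For $\eta\in[0,1]$, $0\le e\lesssim1$ and $\theta\in(0,1)$ it follows that
\begin{equation}\label{eq:young}
\eta^{q-1}j_b(\xi)|\xi'|\le\theta\eta^qV_b(\xi)+C_\theta V_b(\xi'),\qquad |b|^{p-1}e|\xi|\le\theta V_b(\xi)+C_\theta|b|^pe^2 .
\end{equation}
For the first inequality, distinguish whether $|\xi'|\le\theta\eta|\xi|$ or not. For the second, distinguish whether $e|b|$ is below a small multiple of $|\xi|$ or not.

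Let $0<t_x<t_y$ and $\sigma\in[0,1/2]$. We set
\[
\rho:=(t_y/t_x)^s,\qquad l:=1-t_x/t_y,\qquad \bb:=t_x^{s-1+\sigma}t_y^{s(p-1)},
\]
and introduce the increasing functions
\[
F_1(g):=t_x^{sp-1+\sigma}\big[J(\rho\mathrm e^g-1)-J(\rho-1)\big],\qquad
F_2(g):=t_y^{sp-1+\sigma}\big[J(1-\rho^{-1}\mathrm e^{-g})-J(1-\rho^{-1})\big].
\]
Direct computation gives
\begin{equation}\label{eq:F}
F_1'(g)=(p-1)t_x^{sp-1+\sigma}|\rho\mathrm e^g-1|^{p-2}\rho\mathrm e^g,\qquad F_2'(g)=(t_x/t_y)^{1-\sigma}\mathrm e^{-pg}F_1'(g),
\end{equation}
and
\begin{equation}\label{eq:gamma}
F_1'(0)-F_2'(0)=\gamma(x,y):=(p-1)|Dv|^{p-2}\big(t_x^{s-1+\sigma}t_y^s-t_y^{s-1+\sigma}t_x^s\big).
\end{equation}
The last formula defines an antisymmetric function $\gamma$ on $\HH\times\HH$. For $|g|\lesssim1$ we have
\begin{equation}\label{eq:sizes}
|F_2(g)|\lesssim|F_1(g)|\approx\bb\,j_l(g),\qquad0\le\gamma\lesssim\bb\,l^{p-1}.
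\end{equation}

\begin{lemma}\label{lem:pointwise}
Let $C_0\ge1$. There exist $\nu,c>0$, depending only on $p,s_\star,C_0$, such that $G(\xi):=\sinh(\nu\xi)$ and $H(\xi):=\int_0^\xi G$ satisfy, for all $f_x,f_y\in[-C_0,C_0]$ and $g:=f_y-f_x$,
\[
X:=G(f_y)F_2(g)-G(f_x)F_1(g)-\gamma\,\big(H(f_x)-H(f_y)\big)\ge c\,\bb\,V_l(g).
\]
\end{lemma}

\begin{proof}
\textit{Case 1:} $\rho\ge2\mathrm e^{2C_0}$. By \eqref{eq:F} we have $|(\log F_i')'|\le c_1=c_1(p)$ on $[-2C_0,2C_0]$. Let $\nu\ge c_1+1$, $|a|\le C_0$ and $|\log\theta|\le c_1|\xi|$. Then
\[
G(a+\xi)-\theta G(a)=\tfrac12\mathrm e^{\nu a}(\mathrm e^{\nu\xi}-\theta)+\tfrac12\mathrm e^{-\nu a}(\theta-\mathrm e^{-\nu\xi})
\]
has the sign of $\xi$ and modulus at least $\frac12\mathrm e^{-\nu C_0}|\xi|$. Therefore
\[
X=\int_0^g\big[F_1'(0)G(f_x+\xi)-F_1'(\xi)G(f_x)\big]\dd\xi+\int_0^g\big[F_2'(\xi)G(f_y)-F_2'(0)G(f_y-\xi)\big]\dd\xi\ge cF_1'(0)g^2 .
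\]
In this case $F_1'(0)g^2\approx\bb V_l(g)$.

\textit{Case 2:} $\rho<2\mathrm e^{2C_0}$. Now $t_x\approx t_y$, $F_1'\approx F_2'$ and $\ell:=\log\rho\approx l$. Let $\Xi:=F_1-F_2$. We claim that
\begin{equation}\label{eq:taylor}
|\Xi(g)-\gamma g|\lesssim\bb\,V_l(g).
\end{equation}
By \eqref{eq:F}, $\Xi'(\xi)=F_1'(\xi)\big(1-\mathrm e^{-(1-\sigma)\ell/s-p\xi}\big)$. If $|g|\le\ell/2$, then $|\Xi''|\lesssim\bb\ell^{p-2}$ between $0$ and $g$, and \eqref{eq:taylor} is Taylor's formula. If $|g|>\ell/2$, then $|\Xi(g)|\lesssim|gF_1(g)|$ and $|\gamma g|\lesssim\bb|g|^p$, so \eqref{eq:taylor} follows from \eqref{eq:sizes}.

Let $\overline G$ be the mean of $G$ between $f_x$ and $f_y$. Then
\[
X=(G(f_y)-\overline G)F_2(g)+(\overline G-G(f_x))F_1(g)-\overline G\,(\Xi(g)-\gamma g).
\]
The first two terms are nonnegative. Since $G'\ge\frac\nu2(1+|G|)$, their sum is at least $c_2\nu(1+|\overline G|)\bb V_l(g)$. Neither $c_2$ nor the constant in \eqref{eq:taylor} depends on $\nu$. The claim follows for large $\nu$.
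\end{proof}

The proof of the following robust Poincar\'e inequality follows the idea of \cite{BBM01}.

\begin{lemma}\label{lem:poincare}
Let $B$ be a ball of diameter one and $|f|\lesssim1$ on $B$. Then
\[
\iint_{B\times B}|Df|^2\lesssim\iint_{B\times B}V_{t_x-t_y}(Df)\,K .
\]
\end{lemma}

\begin{proof}
The function $V_1$ is convex, because $V_1''(\xi)=(1+\xi)^{p-4}(2+4(p-1)\xi+p(p-1)\xi^2)$ for $\xi>0$. Hence $P(h):=\int_{B\cap(B-h)}V_1\big((f(x+h)-f(x))/|h|\big)\dd x$ satisfies $P(h)\le P(h/2)$, and
\[
P_i:=\int_{2^{-i-1}<|h|\le2^{-i}}\Big(\frac{|h_d|}{|h|}\Big)^pP(h)\frac{\mathrm dh}{|h|^d}
\]
is nondecreasing in $i\ge0$. We have $V_{h_d}(\xi)\ge|h_d|^pV_1(\xi/|h|)$. So for every $i$ the right-hand side of the claim dominates $(1-s)\sum_{i'\ge i}2^{-i'p(1-s)}P_{i'}\gtrsim2^{-ip}P_i$. Therefore it dominates
\[
\sum_{i\ge0}2^{-i(p+1)}P_i\gtrsim\iint_{B\times B}|t_x-t_y|^p|Df|^2 .
\]
For all $x,y\in B$, a fixed portion of the points of $B$ has a height at distance $\ge c$ from both $t_x$ and $t_y$. Averaging the triangle inequality over these points completes the proof.
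\end{proof}

\subsection{Comparison with the half-space solution}
Let $f:=\log(U/v)$ in $\HH$, $\kappa:=\frac12s_\star\min\{1,p-1\}$, and
\[
\|g\|_{z,r}^2:=r^{-n-\kappa}\int_{Q_r(z)}|g|^2|t|^{\kappa-1}\dd x .
\]
Let $\log\lambda_{z,r}$ be the mean of $f$ over $Q_r^+(z)$, and let $a_{z,r}$ be the mean of $\nabla_{x'}\Psi$ over $Q_r(z)$, both with respect to $|t|^{\kappa-1}\mathrm dx$. For $z\in\Delta_1$ we define
\[
\alpha_0(z,r):=\begin{cases}\|(f-\log\lambda_{z,r})\1_\HH\|_{z,r},&r\le1,\\1,&r>1,\end{cases}\qquad
\beta_0(z,r):=\|\nabla\Psi-(a_{z,r},0)\|_{z,r},
\]
and, for $r\le1$,
\[
\alpha(z,r):=\sup_{R\ge1}R^{-\kappa}\alpha_0(z,Rr),\qquad\beta(z,r):=\sup_{R\ge1}R^{-\kappa}\beta_0(z,Rr),\qquad E:=\alpha+\beta .
\]
By Lemma~\ref{lem:carleson}, $|f-f(z,r)|\lesssim\log(2r/t)$ on $Q_r^+(z)$. Thus $\lambda_{z,r}\approx r^{-s}U(z,r)$ and $r^\kappa\le E(z,r)\lesssim1$. For $r\le r'\le2r$, each of the five quantities at $(z,r)$ is bounded by $C$ times its value at $(z,r')$.

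\begin{lemma}\label{lem:beta}
We have $\int_0^1\int_{\Delta_1}\beta(z,r)^2\dd z\frac{\mathrm dr}r\lesssim1$.
\end{lemma}

\begin{proof}
Since $\beta^2\lesssim\sum_{i\ge0}4^{-i\kappa}\beta_0(z,2^ir)^2$ and $\beta_0\lesssim1$, it suffices to treat $\beta_0$. After a cutoff we may assume $\|\nabla\varphi\|_{L^2}\lesssim1$. For $|y|,|t|\le r$, the Fourier transform of $z\mapsto\nabla\Psi(z+y,t)-(\nabla_{x'}\Psi(z,r),0)$ is bounded by $C|\xi\hat\varphi(\xi)|\min\{r|\xi|,(1+|t\xi|)^{-1}\}$. Here we used $\nabla\hat\vartheta(0)=0$. Hence
\[
\int_{\R^n}\beta_0(z,r)^2\dd z\lesssim\int_{\R^n}|\xi\hat\varphi(\xi)|^2\min\{r|\xi|,(r|\xi|)^{-1}\}^\kappa\dd\xi .
\]
Now integrate with respect to $\mathrm dr/r$.
\end{proof}

\noindent\textbf{Normalization at $(z,r)$.} Let $z\in\Delta_1$, $r\le1$ and $a:=a_{z,r}$. We replace $u$ by
\[
x\mapsto\lambda_{z,r}^{-1}r^{-s}\,u\big(z+rx',\,\varphi(z)+rt+r\,a\cdot x'\big).
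\]
This replaces $K$ by $K_a(h):=K(h',h_d+a\cdot h')$, a kernel of the same type. The function $U$ is only translated, rescaled and divided by a constant, while an affine function is subtracted from the rescaled $\varphi$ and $\Psi$. Afterwards $\varphi(0)=0$, $\lambda_{0,1}=1$ and $a_{0,1}=0$. In this situation we write $E=E(z,r)$ and $\beta=\beta(z,r)$, extend $f$ by zero to $\HH^c$, and set
\[
w:=U-v,\qquad R_*:=\max\{8,E^{-1/\kappa}\}.
\]
Note that $rR_*\le8$. Telescoping the means over dyadic radii and using Lemma~\ref{lem:carleson}, we obtain
\begin{equation}\label{eq:growth}
\begin{gathered}
\|\nabla\Psi\|_{0,R}\lesssim\beta R^\kappa\qquad\text{for }R\ge1,\\
\|f\|_{0,R}\lesssim ER^\kappa\lesssim1,\qquad U\lesssim R^s\ \text{ and }\ |w|\le\max\{U,v\}|f|\lesssim R^s|f|\ \text{ in }Q_R,\qquad\text{for }1\le R\le2R_* .
\end{gathered}
\end{equation}
Let $m$ be the Hardy--Littlewood maximal function of $|\nabla\Psi|\1_{Q_4}$. Since $|t|^{\kappa-1}$ is an $A_2$-weight, $\|m\|_{0,4}\lesssim\beta$. By the pointwise Sobolev inequality \cite{Haj96}, $e\lesssim m_x+m_y$ on $Q_4\times Q_4$.

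The remaining lemmata of this section refer to the normalized situation.

\begin{lemma}\label{lem:tail}
Let $\pi(\mathrm dy):=(1-s)|y|^{-d-sp}\1_{Q_4^c}\dd y$. Then $\int(1+U^{p-1}+v^{p-1})\dd\pi\lesssim1$. There is a function $\Theta$ with $\int_0^3\Theta^2\lesssim E^2$ such that for $x\in Q_3^+$ and $\theta\in(0,1]$
\begin{gather}
\int|J(\theta U_x-U_y)-J(\theta v_x-v_y)|\,\pi(\mathrm dy)\lesssim|f_x|+\Theta(\theta v_x),\label{eq:tail1}\\
\int|y|^{s(p-1)}e(x,y)\,\pi(\mathrm dy)\lesssim m_x+\beta.\label{eq:tail2}
\end{gather}
Moreover, $T:=|f|+\Theta(v)+m+\beta$ satisfies $\int_{Q_3^+}T^2t^{s-1}\dd x\lesssim E^2$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{lem:carleson}. By the same lemma and \eqref{eq:growth}, the region $y\notin Q_{R_*}$ contributes at most $CR_*^{-s}\lesssim E$ to \eqref{eq:tail1}. Let $b:=\theta v_x\le3$ and $y\in Q_{2R}\setminus Q_R$ with dyadic $R\in[4,R_*]$.

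If $p\ge2$, the integrand is $\lesssim R^{s(p-2)}(|f_x|+|w_y|)$. So the annulus contributes at most $CR^{-s}|f_x|+CR^{\kappa-s}E$, and $\Theta=E$ works.

Let $p<2$. For $y\notin\HH$ the integrand is at most $|U_x^{p-1}-v_x^{p-1}|\lesssim|f_x|$. For $y\in\HH$ it is $\lesssim|b-v_y|^{p-2}(|f_x|+|w_y|)$. We have $\fint_{Q_{2R}^+}|b-v_y|^{p-2}\dd y\lesssim1$ and $\int_0^3|b-v_y|^{p-2}\dd b\lesssim1$. By the Cauchy--Schwarz inequality and \eqref{eq:growth},
\[
\Theta_R(b):=R^{-sp}\fint_{Q_{2R}^+}|b-v_y|^{p-2}|w_y|\dd y\qquad\text{satisfies}\qquad\|\Theta_R\|_{L^2(0,3)}\lesssim R^{\kappa-s(p-1)}E .
\]
Hence $\Theta:=E+\sum_R\Theta_R$ works.

Let $\overline\Psi$ be the mean of $\Psi$ over $Q_4$. Then $|\Psi_x-\overline\Psi|\lesssim m_x$, and $\fint_{Q_{2R}}|\Psi-\overline\Psi|\lesssim\beta R^{1+\kappa}$ by Poincar\'e's inequality. Thus the mean of $e(x,\cdot)$ over $Q_{2R}\setminus Q_R$ is $\lesssim m_x+\beta R^\kappa$, which gives \eqref{eq:tail2}. The last claim follows from $\mathrm dv=st^{s-1}\mathrm dt$ and $\kappa\le s$.
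\end{proof}

\begin{lemma}\label{lem:caccioppoli}
We have
\begin{gather}
\iint_{Q_4\times Q_4}|Dv|^pK\lesssim1,\qquad\iint_{Q_4\times Q_4}|Dv|^pe^2K\lesssim\beta^2,\qquad\iint_{Q_4\times Q_4}V_{Dv}(|h|w_y)K\lesssim E^2,\label{eq:lower}\\
\iint_{Q_2\times Q_4}V_{Dv}(Dw)K\lesssim E^2.\label{eq:cacc}
\end{gather}
\end{lemma}

\begin{proof}
From $|Dv|\lesssim\min\{|h|^s,|t_y|^{s-1}|h|\}$ we get $\int_{Q_4}|Dv|^pK\dd x\lesssim1+|\log|t_y||\lesssim|t_y|^{\kappa-1}$. This gives the first two bounds. In the third we may assume $y\in\HH$. If $p\ge2$, then $V_{Dv}(|h|w_y)\lesssim(|Dv|^p+|h|^p)f_y^2$. If $p<2$ and $x\in\HH$, then $|Dv|\gtrsim|h_d|$, and so $V_{Dv}(|h|w_y)\lesssim|h_d|^{p-2}|h|^2f_y^2$. If $p<2$ and $x\notin\HH$, then $V_{Dv}(|h|w_y)\lesssim|h|^pV_{v_y}(w_y)\lesssim|h|^pf_y^2$. Since $\int_{|h|\le20}(|h_d|^{p-2}|h|^2+|h|^p)K\dd h\lesssim1$, the third bound follows.

Let $\eta\in C_c^\infty(Q_3)$ with $0\le\eta\le1$ and $\eta=1$ on $Q_2$. We test the equations for $U$ and $v$ with $\psi:=\eta^qw$ and subtract. By \eqref{eq:e} and Lemma~\ref{lem:tail},
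\[
\iint_{Q_4\times Q_4}(J(DU)-J(Dv))D\psi\,\tK\lesssim\iint_{Q_4\times Q_4}|Dv|^{p-1}e\,|D\psi|K+\int_{Q_3^+}|w|T .
\]
The last integral is $\lesssim E^2$. By symmetry we may restrict to $\eta_x\ge\eta_y$, where $|D\psi-\eta_x^qDw|\lesssim\eta_x^{q-1}|h||w_y|$. Using \eqref{eq:young} and absorbing, we arrive at
\[
\iint_{Q_4\times Q_4}\max\{\eta_x,\eta_y\}^qV_{Dv}(Dw)K\lesssim\iint_{Q_4\times Q_4}\big(V_{Dv}(|h|w_y)+|Dv|^pe^2\big)K+E^2\lesssim E^2.\qedhere
\]
\end{proof}

\subsection{A robust square function estimate}
For $x\in\HH$ let
\[
\var(x):=\fint_{B_{t/2}(x)}\fint_{B_{t/2}(x)}|Df|^2 .
\]
By Lemma~\ref{lem:carleson}, $\var\lesssim1$. In the next lemma it is essential that $C$ depends neither on $\sigma$ nor on $\delta$.

\begin{lemma}\label{lem:key}
Let $0<\sigma\le\kappa/2$, $0<\delta<1/100$ and $\cB:=\int_{Q_4^+}f^2\min\{t/\delta,\delta/t\}^{\kappa/2}\frac{\mathrm dx}t$. Then
\[
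\int_{\Delta_{1/2}\times(6\delta,1/2)}\var(x)\,t^{\sigma-1}\dd x\le CE^2+C\delta^\sigma\cB+C_\delta\beta^2 .
\]
\end{lemma}

\begin{proof}
We call a term \emph{admissible} if its modulus is bounded by the right-hand side. With $Z:=Q_4\cap\{t>\delta\}$, the quantity
\begin{equation}\label{eq:admissible}
\int_Zf^2t^{\sigma-1}\big(t^\kappa+(\delta/t)^\kappa\big)\dd x+\delta^{\sigma-1}\int_{Q_4^+\setminus Z}f^2\dd x
\end{equation}
is admissible.

\textit{Step 1: The test functions.} If $\beta\ge c_\delta$, there is nothing to prove. If $\beta$ is small in terms of $\delta$, then $|\Psi|\le\delta/8$ on $Q_{2R_1}$, because $\Psi$ is Lipschitz, vanishes at $0$ and satisfies \eqref{eq:growth}. Lemma~\ref{lem:flat} then yields
\[
|f|\le C_0\ \text{ in }Z,\qquad U\lesssim\delta^s\ \text{ in }Q_4\setminus Z,
\]
with $C_0$ independent of $\delta$. Let $G,H$ be given by Lemma~\ref{lem:pointwise}. Let $\eta(x):=\eta_0(x)\eta_1(t/\delta)$ with smooth cutoff functions such that $\supp\eta_0\subset Q_2$, $\eta_0=1$ on $Q_1$, $\eta_1=0$ on $(-\infty,2]$ and $\eta_1=1$ on $[3,\infty)$. We set
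\[
\psi_1:=\eta^qG(f)\,t^{s-1+\sigma},\qquad\psi_2:=\eta^qH(f).
\]
Both functions are products of a bounded Lipschitz function of $x$ and a Lipschitz function of $w/\max\{v,\delta^s\}$ which vanishes at zero. Hence $|D\psi_i|\le C_\delta(|Dw|+|h||w_y|)$ on $Q_4\times Q_4$. By \eqref{eq:young} and Lemma~\ref{lem:caccioppoli},
\begin{equation}\label{eq:coefficient}
C_\delta\iint_{Q_4\times Q_4}|Dv|^{p-1}e\,|D\psi_i|\,K\quad\text{is admissible, for any constant }C_\delta .
\end{equation}
We test the equation for $U$ with $\mathrm e^{(1-p)f}\psi_1$, the equation for $v$ with $\psi_1$, and subtract. Pairs with one point outside of $Q_4$ contribute at most $C\int_{Q_2^+}t^{s-1}|f|T\lesssim E^2$, by Lemma~\ref{lem:tail}. Together with \eqref{eq:coefficient} this shows that $\iint_{Q_4\times Q_4}I\,\tK$ is admissible, where
\[
I:=J(DU)\,D(\mathrm e^{(1-p)f}\psi_1)-J(Dv)\,D\psi_1 .
\]

\textit{Step 2: The bottom layer.} For $x\in\supp\eta$ and $y\in Q_4\setminus Z$ we have
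\[
I=t_x^{sp-1+\sigma}\eta_x^qG(f_x)\big[J(1-U_y/U_x)-J(1-v_y/v_x)\big].
\]
This vanishes for $t_y\le0$. Otherwise $v_y/v_x\le2^{-s}$, $U_y/U_x\lesssim1$ and $|w_y|\lesssim\delta^s|f_y|$, so that
\[
|I|\lesssim t_x^{sp-1+\sigma}(\delta/t_x)^s(f_x^2+f_y^2).
\]
The horizontal integral of $K$ is $\lesssim t_x^{-1-sp}$. Thus the contribution of these pairs is bounded by a multiple of \eqref{eq:admissible}, and $\iint_{Z\times Z}I\,\tK$ is admissible.

\textit{Step 3: The main region.} Let $x,y\in Z$. By symmetry we assume $t_x<t_y$, and we use the notation of Lemma~\ref{lem:pointwise}. Then
\[
I=\eta_y^qG(f_y)F_2(g)-\eta_x^qG(f_x)F_1(g)=\eta_x^qX+\gamma D\psi_2-D(\eta^q)\big(\gamma H(f_y)+G(f_y)F_2(g)\big).
\]
We have $|D(\eta^q)|\lesssim\eta_x^{q-1}|D\eta|+|D\eta|^q$, $|G(f)|\lesssim|f|$ and $H(f)\lesssim f^2$. Therefore Lemma~\ref{lem:pointwise}, \eqref{eq:sizes} and \eqref{eq:young} give
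\begin{equation}\label{eq:I}
I\ge c\,\eta_x^q\bb V_l(g)+\gamma D\psi_2-C\bb\,(f_x^2+f_y^2)\,Y,\qquad Y:=l^{p-1}|D\eta|+l^{p-2}|D\eta|^2+|D\eta|^p .
\end{equation}
Let $\varsigma:=\min\{1,|h|/t_y\}\ge l$. Since $|D\eta|\lesssim|h|+l\1_{\{t_x\le3\delta\}}$ and $|h|\lesssim\varsigma(t_x+|h|)$,
\[
Y\lesssim\big((t_x+|h|)^\kappa+(\delta/t_x)^\kappa\big)\,(l^{p-2}\varsigma^2+\varsigma^p).
\]
For $t_x=1$ and for $t_y=1$, respectively, we have
\begin{gather*}
\int_{t_y>1}t_y^{s(p-1)}(1+|h|)^\kappa(l^{p-2}\varsigma^2+\varsigma^p)K\dd y\lesssim1,\\
\int_{0<t_x<1}t_x^{s-1-\kappa}(1+|h|)^\kappa(l^{p-2}\varsigma^2+\varsigma^p)K\dd x\lesssim1 .
\end{gather*}
Indeed, for $|h|\le1/2$ the integrands are $\lesssim(|h_d|^{p-2}|h|^2+|h|^p)K$, and the remaining parts converge because $\kappa\le s/2$ and $p>1$. By scaling, the integral of $\bb YK$ in either variable is $\lesssim t^{\sigma-1}(t^\kappa+(\delta/t)^\kappa)$, where $t$ is the height of the other point. So the last term in \eqref{eq:I} contributes an admissible amount.

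\textit{Step 4: The drift term.} On $Z\times Z$ we have $|\gamma|\le C_\delta|Dv|^{p-1}$. By \eqref{eq:coefficient} we may replace $\tK$ by $K$ in $\iint_{Z\times Z}\gamma D\psi_2\,\tK$. We may also replace $Z\times Z$ by $\HH\times\HH$, because \eqref{eq:sizes} gives
\[
\int_{\HH\setminus Z}|\gamma|K\dd y\lesssim t_x^{\sigma-1}\big(t_x^s+(\delta/t_x)^s\big)\qquad\text{for }x\in\supp\eta .
\]
The resulting integral converges absolutely. To compute it, we first restrict to $|\log(t_y/t_x)|>\theta$ and use the antisymmetry of $\gamma$. The horizontal integral of $K$ is a positive multiple of $|t_x-t_y|^{-1-sp}$. With $\varrho=t_y/t_x$, the integrand in $\varrho$ is therefore $|1-\varrho^s|^{p-2}(\varrho^s-\varrho^{s-1+\sigma})|1-\varrho|^{-1-sp}$. We substitute $\varrho\to1/\varrho$ on $(1,\infty)$ and use
\[
(\varrho^s-\varrho^{s-1+\sigma})+(\varrho^{s-1}-\varrho^{s-\sigma})=\varrho^{s-1}(1-\varrho^\sigma)(1-\varrho^{1-\sigma}).
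\]
As $\theta\to0$ we obtain, with some $c_K>0$,
\begin{equation}\label{eq:drift}
\iint_{\HH\times\HH}\gamma D\psi_2\,K=c_K\int_\HH\psi_2\,t^{\sigma-1}\dd x\int_0^1\frac{(1-\varrho^s)^{p-2}\varrho^{s-1}(1-\varrho^\sigma)(1-\varrho^{1-\sigma})}{(1-\varrho)^{1+sp}}\dd\varrho\ge0 .
\end{equation}

\textit{Step 5: Conclusion.} We have shown that the integral of $\eta_x^q\bb V_l(g)K$ over $\{x,y\in Z\mid t_x<t_y\}$ is admissible. Let $x_0\in\Delta_{1/2}\times(6\delta,1/2)$ have height $t$. On $B_{t/2}(x_0)$ we have $\eta=1$, $\bb\approx t^{sp-1+\sigma}$ and $l\approx|h_d|/t$. Lemma~\ref{lem:poincare} and scaling give
\[
\var(x_0)\,t^{\sigma-1}\lesssim t^{-d}\iint_{B_{t/2}(x_0)^2\cap\{t_x<t_y\}}\bb V_l(g)K .
\]
Integration in $x_0$ proves the lemma.
\end{proof}

We now return to the original $u$.

\begin{proposition}\label{prop:square}
We have $\displaystyle\int_0^1\int_{\Delta_1}E(z,r)^2\dd z\frac{\mathrm dr}r\lesssim1$.
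\end{proposition}

\begin{proof}
Fix $r_1\in(0,1)$, write $\langle g\rangle:=\int_{r_1}^1\int_{\Delta_1}g(z,r)\dd z\frac{\mathrm dr}r$, and let $S:=\langle\var\rangle<\infty$. No constant below depends on $r_1$. Since $\var\lesssim1$, Fubini's theorem gives, for $R\le8$ and $\theta\le4$,
\begin{equation}\label{eq:fubini}
\Big|\Big\langle\fint_{\Delta_{Rr}(z)}\var(y,\theta r)\dd y\Big\rangle-S\Big|\lesssim1+|\log\theta| .
\end{equation}

\textit{Step 1:} Let $\bar f_{z,r}$ be the mean of $f$ over $\Delta_r(z)\times(r/2,r)$. For $i\ge0$ we have
\begin{equation}\label{eq:chain}
\fint_{\Delta_r(z)\times(2^{-i-1}r,2^{-i}r)}|f-\bar f_{z,r}|^2\lesssim(i+1)\int_{2^{-i-1}}^1\fint_{\Delta_{2r}(z)}\var(y,\theta r)\dd y\frac{\mathrm d\theta}\theta .
\end{equation}
Indeed, consider a box whose dimensions are comparable to its distance from $\partial\HH$. By a finite chain of overlapping balls, the variance of $f$ on this box is bounded by $C$ times the mean of $\var$ over it. For $y\in\Delta_r(z)$ we telescope along $\bar f_{y,2^{-i}r},\dots,\bar f_{y,r},\bar f_{z,r}$, apply the Cauchy--Schwarz inequality, and average in $y$. This gives \eqref{eq:chain}.

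By \eqref{eq:fubini}, the bracket $\langle\cdot\rangle$ of the left-hand side of \eqref{eq:chain} is $\lesssim(i+1)^2(S+i+1)$. The same holds with $4r$ in place of $r$. Summing with the weights $2^{-i\kappa}$ gives $\langle\alpha_0^2\rangle\lesssim S+1$. Since $\alpha^2\lesssim\sum_i4^{-i\kappa}\alpha_0(z,2^ir)^2$, Lemma~\ref{lem:beta} yields
\begin{equation}\label{eq:ES}
\langle E^2\rangle\lesssim S+1 .
\end{equation}
Let $\cB(z,r)$ be the quantity from Lemma~\ref{lem:key} after normalization at $(z,r)$. We sum with the weights $\min\{2^{-i}/\delta,2^i\delta\}^{\kappa/2}$ and use $|\bar f_{z,4r}-\log\lambda_{z,r}|\lesssim E$. This gives $\langle\cB\rangle\le C(\log\delta)^2S+C_\delta$.

\textit{Step 2:} We apply Lemma~\ref{lem:key} at every $(z,r)$ and take $\langle\cdot\rangle$. By \eqref{eq:fubini}, Step 1 and Lemma~\ref{lem:beta},
\[
S\int_{6\delta}^{1/2}\theta^{\sigma-1}\dd\theta\le c_1S+c_1\delta^\sigma(\log\delta)^2S+C_\delta,
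\]
where $c_1$ is independent of $\sigma$ and $\delta$. As $\delta\to0$, the integral tends to $2^{-\sigma}/\sigma$ and $\delta^\sigma(\log\delta)^2\to0$. We first fix $\sigma$ with $2^{-\sigma}/\sigma\ge c_1+2$ and then a small $\delta$. This gives $S\lesssim1$. The claim follows from \eqref{eq:ES} as $r_1\to0$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

We first construct the measure $\mu$ and then compare it with the corresponding measure for $v$. Let $W$ be Lipschitz and let $O$ be open with $\supp W\subset O\Subset B_N$. We define
\begin{gather*}
K^W(x,y):=\partial_dK(h)\,DW+K(h)\big(\partial_dW(x)+\partial_dW(y)\big),\\
\mathcal T_u(W):=\iint_{O\times O}|Du|^pK^W+2\iint_{O\times O^c}\big(|Du|^p-u_y^p\big)K^W .
\end{gather*}

\begin{lemma}\label{lem:rellich}
There is a nonnegative Radon measure $\mu$ such that $\mathcal T_u(W)=\int W(z,\varphi(z))\,\mu(\mathrm dz)$ for all $W$. For the solution $v$ in $\HH$ and the kernel $K_a$, $|a|\le M$, this measure is $c(a)\dd z$, where $c(a)\approx1$ depends continuously on $a$.
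\end{lemma}

\begin{proof}
For small $\tau>0$ the map $T_\tau(x):=x+\tau W(x)e_d$ is bi-Lipschitz and increasing on vertical lines. Let $u_\tau:=u\circ T_\tau^{-1}$. We change variables in the energy of $u_\tau$ on $O\times O$, and on $O\times O^c$ after subtracting $u_y^p$. Dominated convergence gives
\[
\mathcal T_u(W)=\lim_{\tau\to0+}\frac1\tau\iint\big(|Du_\tau|^p-|Du|^p\big)K .
\]
In particular, $\mathcal T_u$ is a linear functional which does not depend on $O$. If $W\ge0$ on $\partial\Omega$, then $u_\tau-u$ is a test function for \eqref{eq:main}. Hence the last integral equals
\begin{equation}\label{eq:bregman}
\iint\big(|Du_\tau|^p-|Du|^p-pJ(Du)\,D(u_\tau-u)\big)K,
\end{equation}
whose integrand is nonnegative by convexity. Thus $\mathcal T_u(W)$ depends only on $W|_{\partial\Omega}$ and is a positive functional of it. This gives $\mu$.

The argument uses only local energies and the finiteness of the tail, so it applies to $v$. The resulting measure is translation invariant, hence equal to $c(a)\dd z$. The upper bound and the continuity of $c(a)$ follow from the formula for $\mathcal T_v$. Finally, let $W\ge0$ with $W=1$ on $Q_1$. Then $v_\tau=0$ on $Y_\tau:=\Delta_{1/2}\times(0,\tau)$, and \eqref{eq:bregman} is at least $(p-1)\iint_{Y_\tau\times Y_\tau}|Dv|^pK_a\gtrsim\tau$. So $c(a)\gtrsim1$.
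\end{proof}

\begin{lemma}\label{lem:flux}
For $\chi\in C_c^\infty(\Delta_1)$, $z\in\Delta_1$ and $r\le1$ we have
\[
\Big|r^{-n}\int\chi\Big(\frac{y-z}r\Big)\mu(\mathrm dy)-c(a_{z,r})\,\lambda_{z,r}^p\int\chi\Big|\le C_\chi\,\lambda_{z,r}^p\,E(z,r).
\]
\end{lemma}

\begin{proof}
We normalize at $(z,r)$. The shear commutes with vertical variations. By scaling, the claim becomes
\[
|\mathcal T_u(W_0\circ\Phi^{-1})-\mathcal T_v(W_0)|\le C_\chi E,
\]
where $W_0\in C_c^\infty(Q_1)$ is an extension of $\chi$. In the first term we take $O=\Phi(Q_4)$ and change variables by $\Phi$. We obtain the formula for $\mathcal T_U(W_0)$ with $O=Q_4$, except that $K^{W_0}$ is replaced by another kernel $K'$. Both kernels vanish unless one of the two points lies in $Q_1$. Since $k\in C^2$ and $(\partial_d(W_0\circ\Phi^{-1}))\circ\Phi=\partial_tW_0/(1+\partial_t\Psi)$, we have
\[
|K'|\le C_\chi K,\qquad|K'-K^{W_0}|\le C_\chi eK .
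\]
On $Q_4\times Q_4$ we use
\[
\big||DU|^p-|Dv|^p\big|\lesssim V_{Dv}(Dw)+|Dv|^{p/2}V_{Dv}(Dw)^{1/2}.
\]
By Lemma~\ref{lem:caccioppoli} and the Cauchy--Schwarz inequality, this region contributes at most $C_\chi(E^2+E+\beta)\le C_\chi E$.

Let $x\in Q_1^+$ and $y\notin Q_4$. Then $|DU|^p-U_y^p=pU_x\int_0^1J(\theta U_x-U_y)\dd\theta$, and likewise for $v$. By Lemma~\ref{lem:tail}, the difference of the two $y$-integrals is bounded by $C_\chi$ times
\[
|f_x|+v_x\int_0^1\Theta(\theta v_x)\dd\theta+m_x+\beta\lesssim|f_x|+m_x+E .
\]
The integral of this over $Q_1^+$ is $\lesssim E$. For $x\in Q_1\setminus\HH$ both integrands vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
After a rigid motion and a dilation, the standing assumption holds, $z_0=0$, and the radius of $\Sigma$ is a small constant. Below, $r$ is a free variable. Fix a radial $0\le\chi\in C_c^\infty(\Delta_1)$ with $\int\chi=1$ and $\chi>0$ on $\overline{\Delta_{1/2}}$, and set
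\[
\mu_r(z):=r^{-n}\int\chi\Big(\frac{y-z}r\Big)\mu(\mathrm dy),\qquad X_r(z):=r^{-n}\int\frac{y-z}r\,\chi\Big(\frac{y-z}r\Big)\mu(\mathrm dy).
\]

\textit{Step 1:} For $z\in\Delta_1$ and $r\le1$ we claim that
\begin{equation}\label{eq:mu}
r^{-n}\mu(\Delta_r(z))\approx\mu_r(z)\approx\lambda_{z,r}^p\approx\big(r^{-s}U(z,r)\big)^p .
\end{equation}
By rescaling and Lemma~\ref{lem:carleson}, it suffices to show $\mu(\Delta_{1/2})\lesssim\lambda_{0,1}^p\lesssim\mu(\Delta_1)$. The first bound follows from Lemma~\ref{lem:flux} and $E\lesssim1$. By Proposition~\ref{prop:square}, for every $\theta>0$ there are $z\in\Delta_{1/2}$ and $r\in(c_\theta,1/2)$ with $E(z,r)\le\theta$. For a small fixed $\theta$, Lemma~\ref{lem:flux} gives $\mu_r(z)\gtrsim\lambda_{z,r}^p\approx\lambda_{0,1}^p$. This proves the second bound.

\textit{Step 2:} We show that $\mu$ is an $A_\infty$-weight. The functions $\nabla\chi$ and $y\chi(y)$ have mean zero. So Lemma~\ref{lem:flux} and \eqref{eq:mu} yield $|X_r|+r|\nabla\mu_r|\lesssim E(\cdot,r)\mu_r$. Since $\partial_r\mu_r=\dv X_r$,
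\[
\Big|\frac{\mathrm d}{\mathrm dr}\int\chi\log\mu_r\dd z\Big|=\Big|\int X_r\cdot\nabla\frac\chi{\mu_r}\dd z\Big|\lesssim1+\frac1r\int_{\Delta_1}E(z,r)^2\dd z .
\]
Multiply $u$ by a constant such that $\lambda_{0,1}=1$. Proposition~\ref{prop:square} and \eqref{eq:mu} then give $\int\chi(\mu_r-\log\mu_r)\le C$ for all $r\le1$. Let $\mu'$ be the density of the absolutely continuous part of $\mu$. Then $\mu_r\to\mu'$ a.e., and Fatou's lemma gives $\int_{\Delta_{1/2}}(\mu'-\log\mu')\le C$. After rescaling, we obtain for every ball $\Delta\subset\Delta_{1/2}$
\[
\frac{\mu(\Delta)}{|\Delta|}\lesssim\exp\Big(\fint_\Delta\log\mu'\Big)\le\fint_\Delta\mu' .
\]
Hence $\mu=\mu'\dd z$ in $\Delta_{1/2}$, $\mu'>0$ a.e., and $\mu'$ satisfies the reverse Jensen inequality. By the theory of $A_\infty$-weights \cite[Chapter IV]{GR85}, there is $\eps_1\approx1$ such that
\begin{equation}\label{eq:weight}
\int_{\Delta_{1/4}}\big((\mu')^{1+\eps_1}+(\mu')^{-2\eps_1}\big)\dd z\lesssim1 .
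\end{equation}

\textit{Step 3:} We prove \eqref{eq:estimate}. If $x=\Phi(y,t)\in\Gamma(\Phi(z,0))$, then $|y-z|\lesssim t\approx d_x$. By \eqref{eq:mu} and Jensen's inequality,
\[
\Big(\frac{u(x)}{d_x^s}\Big)^p\approx\fint_{\Delta_t(z)}\mu',\qquad\Big(\frac{d_x^s}{u(x)}\Big)^{p\eps_1}\lesssim\fint_{\Delta_t(z)}(\mu')^{-\eps_1}.
\]
The middle term in \eqref{eq:estimate} is comparable to $\lambda_{0,1}=1$ by Lemma~\ref{lem:carleson}. So \eqref{eq:estimate} follows with $\eps=p\eps_1$ from \eqref{eq:weight} and the Hardy--Littlewood maximal theorem.

\textit{Step 4:} We prove \eqref{eq:limit}. Almost every $z$ is a Lebesgue point of $\mu'$ and of $\nabla\varphi$, is a point of differentiability of $\varphi$, and satisfies $\mu'(z)>0$ and $\int_0^1E(z,r)^2\frac{\mathrm dr}r<\infty$. Fix such a point. Since $E(z,r)\lesssim E(z,r')$ for $r\le r'\le2r$, we have $E(z,r)\to0$ as $r\to0$. Also $a_{z,r}\to\nabla\varphi(z)$. Thus Lemma~\ref{lem:flux} gives
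\[
\lambda_{z,r}\to\lambda(z):=\Big(\frac{\mu'(z)}{c(\nabla\varphi(z))}\Big)^{1/p}\in(0,\infty).
\]
By \eqref{eq:growth}, the functions $f$ normalized at $(z,r)$ tend to zero in $L^2_{\mathrm{loc}}(\HH)$. By Lemma~\ref{lem:carleson} and the interior H\"older estimate they are locally equicontinuous, so the convergence is locally uniform. This means that $U/t^s\to\lambda(z)$ in every cone with vertex $(z,0)$. In such a cone $t/d_{\Phi(x)}\to(1+|\nabla\varphi(z)|^2)^{1/2}$, because $\varphi$ is differentiable at $z$. Hence
\[
\partial^su(z,\varphi(z))=(1+|\nabla\varphi(z)|^2)^{s/2}\lambda(z).\qedhere
\]
\end{proof}

\section{Harmonic measure and rougher domains}\label{sec:appl}

By truncation, a capacitary potential satisfies $0\le u_B\le1$ and is a supersolution in $\Omega$. By \eqref{eq:weakharnack} and \eqref{eq:harnack} it is bounded from below on compact subsets of $\Omega$, uniformly in $s$. In this section the constants may also depend on the geometric data.

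\begin{proof}[Proof of Corollary~\ref{cor:measure}]
We cover $\partial\Omega$ by finitely many balls of a small fixed radius $r$ to which Theorem~\ref{th:main} applies. Then $N_+:=\cN_r(u_B/d^s)$ is bounded in $L^{p+\eps}(\partial\Omega)$, and $N_-:=\cN_r(d^s/u_B)$ is bounded in $L^\eps(\partial\Omega)$.

If $d_y\ge c$, then $\omega(y)\approx\tau_s(y)$. Otherwise we write $y=z-te_d$ in a local graph chart, with $z\in\partial\Omega$. Then $d_y\approx t$, and $|x-y|\approx t+|x-z|$ for $x\in\Omega$. Lemma~\ref{lem:carleson} and $u_B\le1\lesssim N_+$ give $u_B(x)\lesssim N_+(z)|x-z|^s$ for all $x$. In a ball of radius $ct$ around $z+te_d$ we have $u_B\gtrsim t^s/N_-(z)$. Therefore
\[
N_-(z)^{1-p}\lesssim\frac{\omega(y)}{(1-s)t^{-s}}\lesssim N_+(z)^{p-1}.
\]
We integrate in $z$ and $t$ and use $(1-s)\int_0^1t^{-s}\dd t=1$. The claim follows with $\eps/(p-1)$ in place of $\eps$.
\end{proof}

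\begin{proof}[Proof of Corollary~\ref{cor:cad}]
Lemma~\ref{lem:carleson} holds in chord-arc domains with the same proof, with corkscrew points in place of $\Phi(z,r)$. For $z\in\partial\Omega$ let $F(z,\varrho):=\log(\varrho^{-s}\sup_{B_\varrho(z)}u)$. Then $F$ changes by at most $C$ between nearby balls of comparable size, and $|F(z,|x-z|)-\log(u(x)/d_x^s)|\le C$ for $x\in\Gamma(z)$.

We claim that $\partial\Omega\cap B_\varrho(z)$ contains sets $S_\pm$ of measure at least $c\varrho^n$ such that
\[
\pm\big(F(z',\varrho')-F(z,\varrho)\big)\le C\qquad\text{for }z'\in S_\pm,\ \varrho'\le\varrho .
\]
We may assume $z=0$, $\varrho=1$ and $F(0,1)=0$. The theorem of David and Jerison \cite{DJ90} requires only Ahlfors regularity and two-sided corkscrews, so it applies on both sides of $\partial\Omega$. It provides Lipschitz domains $D_-\subset B_1\cap\Omega$ and $D_+\subset B_1\setminus\Omega$ of uniform character whose boundaries meet $\partial\Omega$ in sets of measure at least $c$.

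Let $u_-$ be the capacitary potential in $D_-$ of a ball of radius $c$. Let $u_+$ be the energy minimizer which equals $u$ outside of $B_2\setminus\overline{D_+}$. By the comparison principle, $cu_-\le u\le u_+$. Moreover $u_+\lesssim1$ in $B_2$. Indeed, $L(u_+\1_{B_4})\le C$ in $B_2\setminus\overline{D_+}$, and we can compare with a multiple of $\psi_+(\cdot+5e_d)$ from the proof of Lemma~\ref{lem:flat}. Now we apply \eqref{eq:estimate} and Lemma~\ref{lem:carleson} to $u_\pm$ near $\partial D_\pm$. Chebyshev's inequality shows that the claimed bounds hold on at least half of $\partial D_\pm\cap\partial\Omega$.

Consider a system of dyadic cubes on $\partial\Omega$ and regard $F$ as a function of the cube. Let $c_1$ be large. By the claim, the maximal subcubes of a cube $Q$ on which $\pm(F-F(Q))>c_1$ cover at most the fraction $1-c$ of $Q$. On these subcubes $\pm(F-F(Q))\le c_1+C$. By iteration, the distribution function of $\sup_{\varrho\le r}|F(\cdot,\varrho)-F(z_0,r)|$ on $\Sigma$ decays exponentially. This is the assertion.
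\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopf}]
It suffices to treat each member $\mathcal K$ of a countable dense family of truncated convex open cones, and directions $\theta$ which point into $\mathcal K$. We split $\{z\in\partial O\mid z+\mathcal K\subset O\}$ into countably many sets $S$ of small diameter. Then $D:=S+\mathcal K\subset O$ is star-shaped with respect to a ball, hence a bounded Lipschitz domain, and $S\subset\partial D$.

Let $u_B$ be a capacitary potential in $D$ and $c_1:=\inf_Bu>0$. The function $u_B$ is continuous up to $\partial D$, see \cite{KKP16}. So $(c_1u_B-u-\delta)_+$ has compact support in $D$ and vanishes on $B$, for every $\delta>0$. Testing with it shows $u\ge c_1u_B$. By Theorem~\ref{th:main}, $\partial^su_B>0$ at $\cH^{d-1}$-a.e.\ point of $S$, and the claim follows.
\end{proof}

\end{document}
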